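# The elasticity exponent of slightly supercritical percolation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Replace every open edge of Bernoulli bond percolation on $\mathbb Z^d$ by an elastic beam. We prove that for $d\ge 11$ all effective elastic moduli of this network are of order $(p-p_c)^4$. This confirms the mean-field exponent predicted by Kantor and Webman (1984), and shows that elasticity and conductivity have different critical exponents. For beams of bending stiffness $\kappa\ge1$, we show that the moduli are of order $(p-p_c)^3\min\{1,\kappa(p-p_c)\}$.

## 1. Introduction

### 1.1 Elasticity in near-critical high-dimensional percolation

A porous solid loses its stiffness as its connectivity falls to the percolation threshold. De Gennes [dG76] suggested that the elastic moduli vanish with the same exponent $t$ as the electrical conductivity. Kantor and Webman [KW84] argued that this fails for networks that resist bending, because a long crooked strand is much easier to bend than to stretch. They predicted a different exponent $f$, with mean-field value $f=4$ against $t=3$. The relation $f=t+2\nu$, where $\nu$ is the correlation length exponent, was proposed soon afterwards [FSHL84, Ro86, Sa86] and agrees with planar simulations [ZBS86].

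We use the beam form of the model [RG85, Fe85], in which vertices can rotate as well as move. Let $\omega$ be nearest-neighbour bond percolation on $\mathbb Z^d$ with parameter $p$. A *deformation* assigns to each vertex a displacement $u(x)\in\mathbb R^d$ and an infinitesimal rotation $W(x)$, which is an antisymmetric $d\times d$ matrix. The *strains* of an oriented edge $e=(x,y)$ are
$$\eta(e)=u(y)-u(x)-\tfrac12\big(W(x)+W(y)\big)(y-x),\qquad \beta(e)=W(y)-W(x).$$
Both vanish exactly when $x$ and $y$ undergo the same rigid motion. For a symmetric matrix $S$, a bending stiffness $\kappa\ge1$ and the box $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$, set
$$\mathcal E_L(S)=\min\sum_{e:\,e\cap\Lambda_L\ne\emptyset}\omega(e)\big(|\eta(e)|^2+\kappa|\beta(e)|^2\big).$$
The minimum is over deformations with $u(x)=Sx$ and $W(x)=0$ outside $\Lambda_L$. The *effective elastic energy* is
$$\overline{\mathcal E}_{p,\kappa}(S)=\lim_{L\to\infty}|\Lambda_L|^{-1}\,\mathbb E_p[\mathcal E_L(S)],$$
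where the limit exists by the usual subadditivity argument. It is a quadratic form in $S$, and its coefficients are the bulk and shear moduli.

**Theorem 1.1.** *Let $d\ge11$. There are constants $c,C>0$ such that, for every $p\in(p_c,1]$ and every symmetric matrix $S$,*
$$c\,(p-p_c)^4|S|^2\le\overline{\mathcal E}_{p,1}(S)\le C\,(p-p_c)^4|S|^2 .$$

We know of no earlier proof of the value $f=4$. The closest result is that of Gu, Hutchcroft and Li [GHL26], who proved $t=3$ in high dimensions. The value $\nu=1/2$ is due to Hara [Ha90] below $p_c$ and, for $d\ge12$, to Martínez-Arevalo [MA26] above $p_c$. Theorem 1.1 therefore also establishes $f=t+2\nu$ in high dimensions.

**Remark.** The range $d\ge11$ is the one in which the critical estimates of Section 2 are known. Apart from these estimates, the lower bound needs only $d>6$. The upper bound also uses $d>10$, in Lemma 4.4. We do not treat $d\le10$.

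Here is the heuristic. Write $\varepsilon=p-p_c$ and $\xi\approx\varepsilon^{-1/2}$. The load is carried by a backbone of density $\varepsilon^2$, made of strands with about $\xi^2$ edges and diameter about $\xi$. A unit strain displaces one end of a strand by $\xi$ relative to the other. Stretching the strand uniformly costs $\xi^{-2}$ per edge, which gives the conductivity exponent $3$. Bending it through an angle of order one costs only $\xi^{-4}$ per edge, which gives $4$.

### 1.2 Stiff beams and the crossover

The heuristic suggests that bending is preferred only when $\kappa\lesssim\xi^2$. We prove this as well. Theorem 1.1 is the case $\kappa=1$ of the following statement.

**Theorem 1.2.** *Let $d\ge11$. With constants depending only on $d$,*
$$\overline{\mathcal E}_{p,\kappa}(S)\asymp(p-p_c)^3\min\{1,\kappa(p-p_c)\}\,|S|^2$$
*for every $p\in(p_c,1]$, every $\kappa\ge1$ and every symmetric matrix $S$.*

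### 1.3 Outline of proof

**A. Torque balance and thinning.** Edges in series carry the same force, and this force creates large torques unless the edges lie close to a line. This bounds the elastic energy by a weighted Dirichlet energy, in which crooked strands have small weight (Section 3). We evaluate the latter on a test function obtained by thinning $\omega$ to a subcritical configuration and averaging. Thinning plays the role of the differential inequality used for the conductivity in [GHL26].

**B. Geometry of strands.** Short strands, nearly straight strands and edges on small cycles are much stiffer than typical strands. Section 4 shows that they are too rare to matter.

**C. Renormalization without local uniqueness.** We use the idea, due to [GHL26], of renormalizing at scale $\xi$ while keeping of order $\xi^{d-6}$ separate clusters in each box. We need a different conclusion: *every* route of good boxes contains of order $\xi^{d-6}$ *edge-disjoint* open paths. Section 5 proves this directly, through a bound on cuts.

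**D. Transmitting a force along a line.** A current may wander at no cost, but a force creates a torque proportional to its distance from its line of action. Section 6 therefore chooses routes that stay within distance of order $\xi$ of straight lines.

### 1.4 Notations

We write $\|\cdot\|$ for the sup norm and $|\cdot|$ for the Euclidean or Frobenius norm. Let $\Lambda_r(x)=x+\Lambda_r$ and $G(x)=(1+\|x\|)^{2-d}$. The midpoint of an edge $e=(x,y)$ is $\hat e$, and $\nabla\phi(e)=\phi(y)-\phi(x)$. The probability that $x$ and $y$ are connected inside $D$ at parameter $s$ is $\tau^D_s(x,y)$, and $D$ is omitted when $D=\mathbb Z^d$.

Constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $d$ unless stated otherwise. Those in $O_p(\cdot)$ may depend on $p$ but not on $L$. Until the final proof, $\varepsilon=p-p_c>0$ is assumed small.

## 2. Percolation background

Let $d\ge11$. The two-point estimate of [Ha08, FH17] and its restricted version [CH20, Theorem 2] state that
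$$\tau_{p_c}(x,y)\lesssim G(x-y)\quad(x,y\in\mathbb Z^d),\qquad \tau_{p_c}^{\Lambda_{2r}}(x,y)\gtrsim G(x-y)\quad(x,y\in\Lambda_r).\tag{2.1}$$
For $s\le p_c$ and $r\ge1$, [HMS23, Theorems 1.1 and 1.2], which build on [KN11], give
$$\tau_s(0,x)\lesssim G(x)e^{-c\sqrt{p_c-s}\,\|x\|},\qquad \mathbb P_s(0\leftrightarrow\partial\Lambda_r)\lesssim r^{-2}e^{-c\sqrt{p_c-s}\,r}.\tag{2.2}$$
Summing the first bound gives, for each fixed $k\ge0$ and all $s<p_c$,
$$\sum_x(1+|x|)^k\tau_s(0,x)\lesssim(p_c-s)^{-1-k/2}.\tag{2.3}$$
Let $\mathcal C(0)$ be the cluster of the origin. By [BA91] and [GJPSWY24, Lemma 2.9] respectively,
$$\mathbb P_{p_c}(|\mathcal C(0)|\ge k)\lesssim k^{-1/2},\qquad \mathbb P_s(0\leftrightarrow\partial\Lambda_r)\lesssim r^{-2}\quad(s\le p_c+r^{-2}).\tag{2.4}$$

We use the BK and tree-graph inequalities freely [AN84, Gr99]. BK also applies to edge-disjoint connections in two coupled configurations $\omega_s\le\omega$, since $\omega$ is the union of $\omega_s$ with an independent percolation. We recall that $G*G(x)\lesssim(1+\|x\|)^{4-d}$, that $G^{*3}(0)<\infty$ for $d>6$, and that $G^{*5}(0)<\infty$ for $d>10$.

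The next lemma is a routine perturbation bound; compare [MA26, Lemma 2.3].

**Lemma 2.1.** *There is $c_0\in(0,1)$ such that, if $|s-p_c|\le c_0r^{-2}$, then $\tau_s^{\Lambda_{2r}}(x,y)\lesssim G(x-y)$ on $\Lambda_{2r}$ and $\tau_s^{\Lambda_{2r}}(x,y)\gtrsim G(x-y)$ on $\Lambda_r$.*

*Proof.* Let $m(s)$ be the maximum of $\tau_s^{\Lambda_{2r}}(x,y)/G(x-y)$. Russo's formula and BK give
$$\partial_s\tau_s^{\Lambda_{2r}}(x,y)\lesssim m(s)^2\sum_{a\in\Lambda_{2r}}G(x-a)G(a-y)\lesssim r^2m(s)^2G(x-y).$$
Since $m(p_c)\lesssim1$, integration shows that $m(s)\lesssim1$ for $s\le p_c+c_0r^{-2}$ if $c_0$ is small. Integrating downwards from $p_c$ and using (2.1) gives the lower bound, after decreasing $c_0$. ∎

Set $\xi=\lfloor c_*\varepsilon^{-1/2}\rfloor$, where $c_*^2=\min\{c_0/100,\,p_c/8\}$. An *arm* from $x$ is an $\omega$-open path in $\Lambda_\xi(x)$ from $x$ to the boundary of this box. Then
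$$\mathbb P(x\text{ has an arm})\lesssim\varepsilon,\qquad \tau_p^{\Lambda_{20\xi}}(x,y)\lesssim G(x-y).\tag{2.5}$$

## 3. Upper bound I: Torque balance and thinning

This section and the next prove the following bound.

**Proposition 3.1.** *We have $\overline{\mathcal E}_{p,\kappa}(S)\lesssim\varepsilon^3\min\{1,\kappa\varepsilon\}|S|^2$.*

### 3.1 Edges in series

Let $\mathsf G$ be the graph on $\Lambda_L\cup\{\mathsf o\}$ formed by the open edges meeting $\Lambda_L$, with all outside vertices identified to the root $\mathsf o$. The *backbone* $\mathsf B$ is the 2-edge-connected component of $\mathsf o$.

An edge is *deep* if it is at distance at least $\xi^5$ from $\Lambda_L^c$. The endpoints of a backbone edge are joined to $\mathsf o$ by edge-disjoint paths, so
$$\mathbb P(e\in\mathsf B)\lesssim\varepsilon^2\qquad\text{for deep }e.\tag{3.1}$$

Two edges of $\mathsf B$ are *in series* if they lie on the same cycles of $\mathsf B$. Equivalently, they coincide or their removal disconnects $\mathsf B$.

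A series class can be oriented and listed as $e_1,\dots,e_m$ with the following structure. Its removal splits $\mathsf B$ into 2-edge-connected *beads* $U_0\ni\mathsf o,U_1,\dots,U_{m-1}$, possibly single vertices, and $e_i$ goes from $U_{i-1}$ to $U_i$, where $U_m=U_0$. Indeed, contracting the components leaves a 2-edge-connected graph in which any two edges form a cut, which is a cycle. Moreover, a bridge of a component would be in series with $e_1$.

For a set of edges $\Sigma$, define
$$r(\Sigma)^2=\min_{\text{lines }\mathcal L}\ \frac1{|\Sigma|}\sum_{e\in\Sigma}\operatorname{dist}(\hat e,\mathcal L)^2 .$$
Partition each series class into *segments*, in a way to be chosen in Section 4. Put $r_e=r(\Sigma)$ if $e$ belongs to the segment $\Sigma$, and $r_e=0$ if $e\notin\mathsf B$. The following lemma is a form of the chain computation in [KW84].

**Lemma 3.2.** *If $\phi:\mathbb Z^d\to\mathbb R^d$ is the identity outside $\Lambda_L$, then*
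$$\mathcal E_L(S)\le8|S|^2\sum_{e\in\mathsf G}|\nabla\phi(e)|^2\min\Big\{1,\frac{\kappa}{1+r_e^2}\Big\}.$$

*Proof.* Let $(u,W)$ be a minimizer, with strains $\eta,\beta$. Every deformation that vanishes outside $\Lambda_L$, with strains $\eta',\beta'$, satisfies
$$\sum_{e\in\mathsf G}\big(\eta\cdot\eta'+\kappa\,\beta\cdot\beta'\big)=0.\tag{3.2}$$
Let $e\neq e'$ be in series, and let $U$ be the component of $\mathsf G\setminus\{e,e'\}$ not containing $\mathsf o$. Apply (3.2) to the deformation equal to $(u_0+Ax,A)$ on $U$ and zero elsewhere, where $A$ is antisymmetric. Only $e$ and $e'$ are strained, so
$$\eta(e)\cdot(u_0+A\hat e)+\kappa\beta(e)\cdot A=\eta(e')\cdot(u_0+A\hat e')+\kappa\beta(e')\cdot A .$$
Taking $A=0$ shows that $\eta$ has a constant value $F$ on the class.

Next take $A=Fy^{\mathsf T}-yF^{\mathsf T}$ with $y=\hat e-\hat e'$. Then $F\cdot Ay=\Delta^2$ and $|A|=\sqrt2\Delta$, where $\Delta=|F|\operatorname{dist}(\hat e',\hat e+\mathbb RF)$. Hence $\Delta\le\sqrt2\kappa|\beta(e)-\beta(e')|$. Choose $e$ to minimize $|\beta|$ on a segment $\Sigma$, and sum the square of this bound over $e'\in\Sigma$. We get
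$$r(\Sigma)^2\sum_\Sigma|\eta|^2\le8\kappa^2\sum_\Sigma|\beta|^2,\qquad\text{and so}\qquad\sum_{e\in\mathsf G}|\eta(e)|^2\Big(1+\frac{r_e^2}\kappa\Big)\le8\,\mathcal E_L(S).$$

Finally, (3.2) applied to $(u-S\phi,W)$ gives $\mathcal E_L(S)=\sum_{e\in\mathsf G}\eta(e)\cdot S\nabla\phi(e)$. The lemma follows from Cauchy–Schwarz and $\kappa\ge1$. ∎

### 3.2 The test function

Let $\ell_e$ be the length of the shortest open cycle of $\mathbb Z^d$ through $e$, with $\ell_e=\infty$ if there is none. Put $\pi_e=\min\{1,\varepsilon\ell_e\}$.

**Lemma 3.3.** *There is an $\omega$-measurable function $\phi$, equal to the identity outside $\Lambda_L$, such that for all $\omega$-measurable weights $w_e\in[0,1]$,*
$$\mathbb E\sum_{e\in\mathsf G}w_e|\nabla\phi(e)|^2\lesssim\varepsilon^{13/11}L^{d/11}\Big(\sum_{e\text{ deep}}\mathbb E\big[(\pi_ew_e)^{11/10};\,e\in\mathsf B\big]\Big)^{10/11}+O_p(L^{d-1}).$$

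*Proof.* **Step 1: construction.** Let $q=p_c-\varepsilon$. Obtain $\omega_q$ from $\omega$ by deleting each open edge independently with probability $2\varepsilon/p$, and call the deleted edges *sprinkled*. Let $\mathcal C_x$ be the $\omega_q$-cluster of $x$. Let $\phi_0(x)$ be the barycentre of $\mathcal C_x$ if $\mathcal C_x\subset\Lambda_L$, and let $\phi_0(x)=x$ otherwise.

Form $\mathsf H$ from $\mathsf G$ by contracting each $\omega_q$-cluster contained in $\Lambda_L$. A vertex of $\mathsf H$ is *essential* if it is connected to $\mathsf o$ and no other non-root vertex separates it from $\mathsf o$. Define $\phi_1$ as follows.

- On essential vertices, $\phi_1=\phi_0$.
- Any other vertex connected to $\mathsf o$ is separated from $\mathsf o$ by a unique essential non-root vertex, and takes the value of that vertex.
- On the remaining vertices, $\phi_1=0$.

For $e\in\mathsf G$, we then have $\nabla\phi_1(e)=0$ unless $e$ joins distinct essential vertices, in which case $\nabla\phi_1(e)=\nabla\phi_0(e)$. Set $\phi=\mathbb E[\phi_1\mid\omega]$.

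For $e=(x,y)$, let $Z_e=|\nabla\phi_1(e)|$ if $e$ is open and deep and $\mathcal C_x\cup\mathcal C_y$ is at distance more than $2\xi$ from $\Lambda_L^c$. Let $Z_e=0$ otherwise. Subcritical cluster diameters have exponential tails, so the terms discarded here contribute $O_p(L^{d-1})$. It remains to bound $\sum_e\mathbb E\big[w_e\,\mathbb E[Z_e\mid\omega]^2\big]$.

**Step 2: moments.** Suppose $Z_e\ne0$. Then $e$ is sprinkled and $\mathcal C_x\ne\mathcal C_y$. By Menger's theorem, these two clusters are joined to $\mathsf o$ in $\mathsf H$ by paths meeting only at $\mathsf o$. In particular $e\in\mathsf B$. Also, every open cycle through $e$ contains a second sprinkled edge. Thus
$$\mathbb P(Z_e\ne0\mid\omega)\lesssim\varepsilon\,\pi_e\mathbf 1_{\{e\in\mathsf B\}}.\tag{3.3}$$

Each of the two paths leaves its cluster through a sprinkled edge, and continues with an arm avoiding $\mathcal C_x\cup\mathcal C_y$. Conditionally on the two clusters, BK and (2.5) bound the probability that $Z_e\neq0$ by $C\varepsilon\cdot\varepsilon^2|\mathcal C_x|\cdot\varepsilon^2|\mathcal C_y|$.

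By Jensen's inequality, $|\mathcal C_x|\,|\phi_0(x)-x|^{22}\le\sum_{a\in\mathcal C_x}|a-x|^{22}$. Applying BK to the two distinct clusters and then (2.3), we obtain
$$\mathbb E[Z_e^{22}]\lesssim\varepsilon^5\sum_{a,a'}\big(1+|a-x|^{22}+|a'-y|^{22}\big)\tau_q(x,a)\tau_q(y,a')\lesssim\varepsilon^{-8}.$$

**Step 3: conclusion.** Hölder's inequality gives
$$\mathbb E[Z_e\mid\omega]^2\le\mathbb P(Z_e\ne0\mid\omega)^{21/11}\,\mathbb E[Z_e^{22}\mid\omega]^{1/11}.$$
Multiply by $w_e$, take expectations and sum over $e$. Apply Hölder's inequality again, with exponents $11/10$ and $11$. Then use (3.3), the moment bound and $\pi_e\le1$. The resulting power of $\varepsilon$ is $21/11-8/11=13/11$. ∎

## 4. Upper bound II: Geometry of the series classes

**Proposition 4.1.** *The segments can be chosen, as a function of $\omega$, so that*
$$\sum_{e\text{ deep}}\mathbb E\Big[\Big(\frac{\pi_e}{1+r_e^2}\Big)^{11/10};\,e\in\mathsf B\Big]\lesssim\varepsilon^{31/10}L^d .$$

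*Proof of Proposition 3.1 assuming Proposition 4.1.* Combine Lemmas 3.2 and 3.3. The choice $w_e=1$, with (3.1), gives the bound $\varepsilon^{13/11+20/11}=\varepsilon^3$. The choice $w_e=(1+r_e^2)^{-1}$, with Proposition 4.1, gives $\kappa\varepsilon^{13/11+31/11}=\kappa\varepsilon^4$. ∎

### 4.1 Runs, segments and chains

Consider a class $e_1,\dots,e_m$. For $1\le i<m$, choose two edge-disjoint paths in $U_i$ from the head of $e_i$ to the tail of $e_{i+1}$, of minimal total length. Their union is a closed trail $\Gamma_i$, which is trivial if the two vertices coincide.

Put $b=\xi^{4/5}$. The bead $U_i$ is *short* if $|\Gamma_i|\le b$. The root bead $U_0$ is never short. Cutting the class at the beads that are not short divides it into *runs*.

A run with at most $\xi^2$ edges is a segment. A longer run is cut into segments of consecutive edges, each having between $\xi^2/3$ and $\xi^2$ edges. The *diameter* of a segment is the sup-norm diameter of the set of endpoints of its edges.

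For consecutive edges $e_i,\dots,e_j$ of a run, the *chain* with these *links* is their union with $\Gamma_i,\dots,\Gamma_{j-1}$. Its *ends* are the tail of $e_i$ and the head of $e_j$. Following the class in both directions, and using that $U_0$ is 2-edge-connected, we see that:

> **(E)** The two ends of a chain are joined to $\mathsf o$ by paths that are edge-disjoint from each other and from the chain.

The same holds for the two attachment vertices of any trail $\Gamma_i$. A segment has diameter at most $\xi^3$, so these paths contain arms whenever the segment contains a deep edge.

**Lemma 4.2.** *Let $b^2\le M\le\xi^2$. Obtain $\omega_s$ from $\omega$ by deleting each edge independently with probability $1/(4M)$. Then $p_c-s\gtrsim1/M$. Given $\omega$, any chain with at most $M$ links contains, with probability at least $1/2$, an $\omega_s$-open path that joins its ends and uses all its links.*

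*Proof.* We have $p_c-s=p/(4M)-\varepsilon\ge p_c/(8M)$, by the choice of $\xi$. The path fails to exist only if a link is deleted or both paths of some $\Gamma_i$ are hit. This has probability at most $1/4+M(b/(4M))^2\le1/2$. ∎

At the cost of a factor $2$, we may therefore replace a chain by a subcritical path before applying BK.

**Lemma 4.3.** *For deep $e$, $b^2\le M\le\xi^2$ and $R\ge\xi$, the probability that $e$ lies in a segment with at most $M$ edges and diameter at least $R$ is $\lesssim\varepsilon^2e^{-cR/\sqrt M}$.*

*Proof.* On this event, some chain has $e$ as its first or last link and reaches distance $R/3$ from its end at $e$. By (E), that end also has an arm disjoint from the chain. Apply Lemma 4.2, BK, (2.2) and (2.5), noting that $R^{-2}\lesssim\varepsilon$. ∎

### 4.2 Cycles and large beads

Call an edge *cyclic* if it lies on an open cycle contained in $\Lambda_{10\xi}(x)$, for one of its endpoints $x$. Otherwise call it *acyclic*.

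**Lemma 4.4.** *(i) For deep $e$, we have $\mathbb E[\ell_e^2;\,e\in\mathsf B\text{ is cyclic}]\lesssim\varepsilon^2$.*

*(ii) Let $x$ be at distance at least $\xi^4$ from $\Lambda_L^c$. The probability that $x$ is an attachment vertex of a trail $\Gamma_i\subset\Lambda_\xi(x)$ with $|\Gamma_i|>b$ is $\lesssim\varepsilon^2b^{-3}$.*

*Proof.* Let $N$ count the tuples $(x_1,\dots,x_5)$ with $x_1=x$ that satisfy two conditions:

- some open closed trail in $\Lambda_{10\xi}(x)$ visits all five points, in any order;
- two entries of the tuple have arms that are edge-disjoint from each other and from the trail.

Splitting the trail at the five points, BK and (2.5) give $\mathbb E N\lesssim\varepsilon^2G^{*5}(0)\lesssim\varepsilon^2$.

In (i), the endpoint $x$ has two edge-disjoint paths to $\mathsf o$. Their last visits to the cycle are two points with the required arms. The remaining two points can be chosen freely on the cycle, so $N\ge\ell_e^2$.

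In (ii), the two attachment vertices have the required arms by (E). The trail has at least $b/d$ vertices and three points are free, so $N\gtrsim b^3$. ∎

### 4.3 Short segments and straight segments

**Lemma 4.5.** *For every $M\ge1$, the expected number of deep acyclic edges lying in segments with at most $M$ edges is $\lesssim\varepsilon^2(M/\xi^2)^{6/5}L^d$.*

*Proof.* By (3.1) we may assume that $M<\xi^2/3$. The segments in question are then whole runs. Put $M'=\max\{M,b^2\}$, so that $M'/\xi^2\le(M/\xi^2)^{1/5}$.

By Lemma 4.3, runs of diameter at least $\xi$ contribute at most
$$C\varepsilon^2e^{-c\xi/\sqrt{M'}}L^d\lesssim\varepsilon^2(M'/\xi^2)^6L^d,$$
which is small enough.

Now consider a run of diameter less than $\xi$ that contains a deep acyclic edge. Each end $x$ of its chain lies in a bead that is not short. There are two possibilities.

1. The bead has a trail contained in $\Lambda_\xi(x)$.
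2. The bead is $U_0$, or its trail leaves $\Lambda_\xi(x)$. In both cases the bead contains two edge-disjoint arms from $x$.

A vertex is an end of at most $2d$ runs. By Lemma 4.4(ii), the expected number of runs with an end of the first type is $\lesssim\varepsilon^2b^{-3}L^d$.

Suppose both ends are of the second type. We claim that the four arms are edge-disjoint. This is clear if the two beads differ. If they coincide, an intersection between arms from different ends would close up the chain into a cycle. That cycle would make every link cyclic, contrary to our assumption.

The four arms are also disjoint from the chain. By Lemma 4.2 with $M'$, BK and (2.3), the expected number of such runs is at most
$$CL^d\varepsilon^4\sum_y\tau_s(0,y)\lesssim\varepsilon^4M'L^d.$$

Since $b^{-3}=\xi^{-4}b^2$, the two types together give $\lesssim\varepsilon^4M'L^d$ runs. Each has at most $M$ edges, and $\varepsilon^4MM'\lesssim\varepsilon^2(M/\xi^2)^{6/5}$. ∎

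**Lemma 4.6.** *For $1\le\rho\le\xi$, the expected number of deep acyclic edges $e\in\mathsf B$ with $r_e\le\rho$ is $\lesssim\varepsilon^2(\rho/\xi)^{9/4}L^d$.*

*Proof.* Let $K=(\xi/\rho)^{1/10}$. By Lemma 4.5, segments with at most $K\rho^2$ edges contribute $\lesssim\varepsilon^2(\rho/\xi)^{57/25}L^d$. By Lemma 4.3, segments of diameter at least $K\xi$ contribute $\lesssim\varepsilon^2e^{-cK}L^d$. Both bounds suffice.

Suppose that the segment of $e$ is of neither kind and that $r_e\le\rho$. Then at least $3K\rho^2/4$ of its edges have their midpoints within distance $2\rho$ of one line. The relevant piece of this line lies within distance $CK\xi$ of $e$. Move the endpoints of that piece to nearby points of $\rho\mathbb Z^d$. This shows that the edges lie in one of at most $(CK\xi/\rho)^{2d}\lesssim K^{22d}$ deterministic tubes $X$ of radius $C\rho$.

For $R\ge\rho$, a tube contains $\lesssim\rho^{d-1}R$ lattice points in any ball of radius $R$. Summing over dyadic $R$ gives
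$$\sup_x\sum_{y\in X}G(x-y)\lesssim\rho^2.\tag{4.1}$$

Fix $X$ and $j=22d+23$. Count the tuples $(x_1,\dots,x_j)\in X^j$ for which some chain in the segment of $e$ starts with the link $e$, in either direction, visits $x_1,\dots,x_j$ in order as endpoints of links, and ends at $x_j$. Repetitions are allowed.

By (E), Lemma 4.2 with $M=\xi^2$, BK and (4.1), the expected number of such tuples is $\lesssim\varepsilon^2\rho^{2j}$. On the other hand, if $X$ contains $3K\rho^2/4$ edges of the segment, then at least half of them lie on one side of $e$, counting $e$ on both sides. There are then $\gtrsim(K\rho^2)^j$ tuples. This event therefore has probability $\lesssim\varepsilon^2K^{-j}$.

A union bound over the tubes gives $\varepsilon^2K^{-23}\le\varepsilon^2(\rho/\xi)^{9/4}$. ∎

*Proof of Proposition 4.1.* For cyclic edges, use $\pi_e^{11/10}\le\varepsilon^{11/10}\ell_e^2$ and Lemma 4.4(i). For acyclic edges, use $\pi_e\le1$ and decompose $r_e$ dyadically. By Lemma 4.6 and (3.1), their contribution is at most a constant times
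$$\varepsilon^2L^d\Big(\xi^{-11/5}+\sum_{\rho=2^i\le\xi}\rho^{-11/5}(\rho/\xi)^{9/4}\Big)\lesssim\varepsilon^2\xi^{-11/5}L^d\lesssim\varepsilon^{31/10}L^d,$$
since $9/4>11/5$. ∎

## 5. Lower bound I: Renormalization at the correlation length

Let $n=\lambda\xi$, where $\lambda$ is a large integer to be fixed below. For $z\in\mathbb Z^d$, put
$$Q_z=\Lambda_{2n}(5nz),\qquad D_z=\Lambda_{14n}(5nz).$$
Sites $z,z'$ are *neighbours* if $\|z-z'\|=1$. A *two-arm edge* is an edge whose endpoints have edge-disjoint arms.

**Proposition 5.1.** *For every $\varrho<1$ there are constants $\lambda,\theta,C_2>0$ such that the following holds for small $\varepsilon$. On an enlarged probability space there is a random set of good sites that stochastically dominates site percolation of parameter $\varrho$, and satisfies:*

*(a) if $z$ is good, then $D_z$ contains at most $C_2n^{d-4}$ two-arm edges;*

*(b) if $z_0,\dots,z_k$ is a sequence of neighbouring good sites with $z_0\ne z_k$, then $\bigcup_iD_{z_i}$ contains at least $\theta n^{d-6}$ edge-disjoint open paths from $Q_{z_0}$ to $Q_{z_k}$.*

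From now on, $q=p_c-c_0n^{-2}$. For large $\lambda$ we have $p_c-q\le\varepsilon/3$. Write $\omega=\omega_q\vee\sigma$, where $\sigma$ is an independent percolation. An edge is *sprinkled* if it is open in $\omega$ but not in $\omega_q$. Independently, *mark* each vertex with probability $n^{-4}$.

### 5.1 Cores

Let $V_z$ be the union of those clusters of $\omega_q$, restricted to $Q_z$, that contain a marked vertex. Given $\alpha\in(0,1)$, such a cluster is a *core* if it has at least $\alpha n^4$ vertices. Let $V_z^*$ be the union of the cores, and let $O_z=V_z\setminus V_z^*$.

**Lemma 5.2.** *For every $\delta>0$ there is $C_1$, independent of $\alpha$ and $\lambda$, such that for large $n$ the following bounds hold with probability at least $1-\delta$:*
$$|V_z|\ge v_0:=C_1^{-1}n^{d-2},\qquad\sum_{x,y\in V_z}G(x-y)\le C_1n^{d-2},\qquad|O_z|\le C_1\sqrt\alpha\,n^{d-2}.$$

We call $Q_z$ *regular* when these bounds hold. The second one implies $|V_z|\le C_1n^{d-2}$.

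*Proof.* Take $z=0$ and write $V=V_0$. Let $Y_x$ be the number of marked vertices in the restricted cluster of $x$.

By (2.1), $\mathbb P(x\in V)\le\mathbb EY_x\lesssim n^{-2}$. For $x\in\Lambda_n$, Lemma 2.1 gives $\mathbb EY_x\gtrsim n^{-2}$. The tree-graph inequality gives $\mathbb EY_x^2\lesssim n^{-2}+n^{-8}n^6$. Hence $\mathbb P(x\in V)\gtrsim n^{-2}$ on $\Lambda_n$, and $\mathbb E|V|\asymp n^{d-2}$.

Distinguishing whether $x$ and $y$ lie in the same cluster, BK gives
$$\mathbb P(x,y\in V)\le\mathbb P(x\in V)\mathbb P(y\in V)+Cn^{-2}\,G*G(x-y).$$
It follows that
$$\operatorname{Var}|V|\lesssim n^{d+2}=o(n^{2d-4}),\qquad\mathbb E\sum_{x,y\in V}G(x-y)\lesssim n^{d-2}.$$
Finally, (2.4) gives
$$\mathbb E|O_0|\lesssim n^dn^{-4}\sum_{k\le\alpha n^4}k^{-1/2}\lesssim\sqrt\alpha\,n^{d-2}.$$
Apply the inequalities of Chebyshev and Markov. ∎

### 5.2 Joining large sets by sprinkling

Let $D$ be a finite subgraph of $\mathbb Z^d$. For disjoint vertex sets $A',B'$ in $D$, let $e(A',B')$ be the number of edges between them, and let $R=D\setminus(A'\cup B')$. Define
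$$J(A',B')=e(A',B')+\sum_{\substack{a\in A',\ x\in R\\ a\sim x}}\ \sum_{\substack{a'\in B',\ y\in R\\ a'\sim y}}\tau_{p_c}^R(x,y).$$

The first differentiation in the next proof is that of Duminil-Copin and Tassion [DT16]. It is combined with a capacity bound in [MA26, Proposition 1.2]. We differentiate a second time.

**Lemma 5.3.** *Let $A,B\subset D$ be disjoint, and let $J_*$ be the minimum of $J(A',B')$ over disjoint sets $A'\supset A$ and $B'\supset B$. Open each edge not meeting $A\cup B$ with probability $p_c$. In addition, open every edge with probability $1-e^{-s}$, where $s\le1$, all independently. Then*
$$\mathbb P(A\not\leftrightarrow B)\le e^{-s^2J_*/4}.$$

*Proof.* In this parametrization, the $s$-derivative of the probability of an increasing event is its expected number of closed pivotal edges.

For $B'\supset B$ disjoint from $A$, let $\mathcal K$ be the set of vertices connected to $A$ in $D\setminus B'$. Put $\varphi_s(B')=\mathbb E\,e(\mathcal K,B')$ and $g(s)=\mathbb P(A\not\leftrightarrow B)$. Conditioning on the set of vertices connected to $B$ gives
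$$-g'(s)\ge g(s)\min_{B'}\varphi_s(B').$$

An edge $ax$ is closed and pivotal for $\{y\in\mathcal K\}$ exactly when $a\in\mathcal K$, $x\notin\mathcal K$, and $x$ is connected to $y$ outside $\mathcal K\cup B'$. Given $\mathcal K$, the edges not meeting $\mathcal K\cup B'$ are independent and open with probability at least $p_c$. Hence
$$\varphi_s+\partial_s\varphi_s\ge\mathbb E\,J(\mathcal K,B')\ge J_*.$$
Therefore $\varphi_s\ge(1-e^{-s})J_*\ge sJ_*/2$. Integrating the inequality for $g$ completes the proof. ∎

Let $z,z'$ be neighbours. Divide the cores of $Q_z$ and $Q_{z'}$ into two groups, with unions $A$ and $B$. The division is *balanced* if
$$|A\cap Q_z|\ge v_0/5\qquad\text{and}\qquad|B\cap Q_{z'}|\ge v_0/5.$$
The pair $(z,z')$ is *linked* if, for every balanced division, $A$ and $B$ remain connected in $D_z$ after the removal of any set of at most $n^{d-6}$ sprinkled edges.

The next proof uses a union bound over divisions, as in [AKS82], and the stability argument of [ACCFR83].

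**Lemma 5.4.** *Given $C_1$, choose $\alpha$ small enough and then $\lambda$ large enough. Then the probability that $Q_z$ and $Q_{z'}$ are regular but $(z,z')$ is not linked is at most $e^{-n^{d-6}}$.*

*Proof.* Constants in this proof may depend on $C_1$, but not on $\alpha$ or $\lambda$. Condition on the marks and on the marked clusters of the two boxes, and assume that both boxes are regular. Fix a balanced division, and let $O=O_z\cup O_{z'}$.

**Step 1: a lower bound on $J_*$.** Let $A_0$ be the set of $x\in A\cap Q_z$ with $\sum_{y\in V_z}G(x-y)\le10C_1^2$. Regularity gives $|A_0|\ge v_0/10$.

For any $x\in\mathbb Z^d$, let $x'$ be a nearest point of $A_0$. Then $\|x'-y\|\le2\|x-y\|$ for all $y\in A_0$. Consequently
$$\sup_x\sum_{y\in A_0}G(x-y)\lesssim1.\tag{5.1}$$
Define $B_0\subset B\cap Q_{z'}$ in the same way.

Let $A'\supset A$ and $B'\supset B$ be disjoint subsets of $D=D_z\setminus O$. A path from $A_0$ to $B_0$ in $D_z$ either visits $O$, or contains a subpath from $A'$ to $B'$ with interior in $D\setminus(A'\cup B')$. Apply BK to an independent critical percolation, and use (2.1) and (5.1). This gives
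$$n^{d-2}\lesssim\sum_{x\in A_0,\ y\in B_0}\tau_{p_c}^{D_z}(x,y)\lesssim|O|+J(A',B').$$
Choose $\alpha$ so small that the term $|O|$ can be absorbed, and so that $|O_z|\le v_0/10$ in every regular box. Then $J_*\gtrsim n^{d-2}$.

**Step 2: removing sprinkled edges.** Let $\omega'=\omega_q\vee\sigma'$, where $\sigma'$ keeps each edge of $\sigma$ independently with probability $1/2$.

Under our conditioning, the edges of $\omega'$ are independent. Those not meeting $V_z\cup V_{z'}$ are open with probability $(p+q)/2\ge p_c+\varepsilon/3$. All others are open with probability at least $\varepsilon/2$. Lemma 5.3 with $s=\varepsilon/3$ shows that $A$ and $B$ are disconnected in $\omega'|_{D_z}$ with probability at most
$$e^{-c\varepsilon^2n^{d-2}}\le e^{-c'\lambda^4n^{d-6}}.$$

Suppose that the removal of at most $n^{d-6}$ sprinkled edges disconnects $A$ from $B$ in $\omega|_{D_z}$. All these edges are closed in $\omega'$ with conditional probability at least $2^{-n^{d-6}}$. So such a set exists with probability at most $2^{n^{d-6}}e^{-c'\lambda^4n^{d-6}}$.

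There are at most $2C_1n^{d-6}/\alpha$ cores, and hence at most $2^{2C_1n^{d-6}/\alpha}$ divisions. The union bound proves the lemma for large $\lambda$. ∎

### 5.3 From sprinkled cuts to arbitrary cuts

Let $\mathcal C$ be a cluster of $\omega_q$ restricted to $D_z$. An *exit* of $\mathcal C$ is a sprinkled edge from $\mathcal C$ to a vertex that is connected in $\omega$, within $D_z\setminus\mathcal C$, to a marked vertex. Let $\deg\mathcal C$ be the number of exits.

**Lemma 5.5.** *For fixed $\lambda$ and $\delta>0$ there is $C_2$ such that, with probability at least $1-\delta$, the box $D_z$ contains at most $C_2n^{d-4}$ two-arm edges and*
$$\sum_{\mathcal C}|\mathcal C|^2\le C_2n^{d+2},\qquad\sum_{\mathcal C}\deg\mathcal C\,(\deg\mathcal C-1)\le C_2n^{d-6}.$$

*Proof.* Constants may depend on $\lambda$, so $\varepsilon\asymp n^{-2}$. By Markov's inequality it suffices to bound the three expectations. The first two bounds follow from BK, (2.5) and (2.1).

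Let $\mathcal A(y)$ be the event that $y$ has an arm or is connected within $\Lambda_\xi(y)$ to a marked vertex. By (2.5), $\mathbb P(\mathcal A(y))\lesssim\varepsilon+n^{-4}\xi^2\lesssim\varepsilon$. Any open path from $y$ to a marked vertex contains a witness of $\mathcal A(y)$.

Take such paths $\gamma$ from $y$ and $\gamma'$ from $y'$. If they are disjoint, then $\mathcal A(y)$ and $\mathcal A(y')$ occur disjointly. Otherwise, let $w$ be the first vertex of $\gamma'$ on $\gamma$. The three paths $\gamma[y,w]$, $\gamma'[y',w]$ and the remainder of $\gamma$ are edge-disjoint. There are two cases.

- One of the first two paths contains an arm from its starting point. The other two paths then join the other starting point to a marked vertex. Again $\mathcal A(y)$ and $\mathcal A(y')$ occur disjointly.
- Neither contains such an arm. Then they stay in $\Lambda_\xi(y)$ and $\Lambda_\xi(y')$ respectively, and the third path witnesses $\mathcal A(w)$.

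By BK and (2.5), the probability that both $y$ and $y'$ are connected to marked vertices is therefore $\lesssim\varepsilon^2+\varepsilon\,G*G(y-y')$.

Given that $\mathcal C$ is a cluster, its boundary edges are sprinkled independently with probability $\lesssim\varepsilon$, and the configuration outside $\mathcal C$ is unconditioned. Hence
$$\mathbb E\sum_{\mathcal C}\deg\mathcal C\,(\deg\mathcal C-1)\lesssim\varepsilon^2\sum_{x,x'\in D_z}G(x-x')\big(\varepsilon^2+\varepsilon\,G*G(x-x')\big)\lesssim n^{d-6}.$$
∎

*Proof of Proposition 5.1.* Call $z$ good if the following hold:

- $Q_z$ and all neighbouring boxes are regular;
- $(z,z')$ is linked for every neighbour $z'$;
- the bounds of Lemma 5.5 hold in $D_z$.

This event depends only on variables in $\Lambda_{15n}(5nz)$, so the range of dependence is bounded independently of all parameters. For large $n$, it fails with probability at most $(3^d+2)\delta$. By [LSS97], the good sites dominate site percolation of parameter $\varrho$ once $\delta$ is small. We fix $\delta$, $C_1$, $\alpha$, $\lambda$ and $C_2$, in this order. Property (a) holds by definition.

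Suppose that (b) fails. By Menger's theorem, a set $F$ of fewer than $\theta n^{d-6}$ edges separates $Q_{z_0}$ from $Q_{z_k}$ in the open subgraph of $\bigcup_iD_{z_i}$. Let $X$ be the set of vertices still connected to $Q_{z_0}$ after $F$ is removed. Since $X$ contains $Q_{z_0}$ and misses $Q_{z_k}$, there are consecutive sites $z,z'$ with
$$|X\cap V_z^*|\ge\tfrac12|V_z^*|,\qquad|X\cap V_{z'}^*|<\tfrac12|V_{z'}^*|.$$

Call a cluster of $\omega_q|_{D_z}$ *damaged* if it contains an endpoint of an edge of $F$. There are at most $2\theta n^{d-6}$ damaged clusters. Let $F'$ be the set of all their exits. By Cauchy–Schwarz and Lemma 5.5,
$$\sum_{\mathcal C\text{ damaged}}|\mathcal C|\le\sqrt{2\theta C_2}\,n^{d-2},\qquad|F'|\le\big(2\theta+\sqrt{2\theta C_2}\big)n^{d-6}.$$
Choose $\theta$ so that these are at most $v_0/5$ and $n^{d-6}$ respectively.

A core of $Q_z$ or $Q_{z'}$ that is not part of a damaged cluster is either contained in $X$ or disjoint from it. Let $B$ be the union of those of the second kind, and let $A$ be the union of all other cores of the two boxes. Since $|V_z^*|,|V_{z'}^*|\ge9v_0/10$, this division is balanced.

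As $(z,z')$ is linked, some open path in $D_z$ joins $A$ to $B$ and avoids $F'$. Extend it inside its final core until it reaches a marked vertex. If this walk met a damaged cluster, the edge following its last visit to that cluster would be an exit, which is impossible.

The walk therefore avoids $F$ and starts in an undamaged core of $A$. So it starts in $X$ and ends outside $X$ without using $F$, a contradiction. ∎

## 6. Lower bound II: Transmitting forces along lines

**Proposition 6.1.** *We have $\overline{\mathcal E}_{p,\kappa}(S)\gtrsim\varepsilon^3\min\{1,\kappa\varepsilon\}|S|^2$.*

We begin with a deterministic inequality.

**Lemma 6.2.** *Let $\gamma$ be a lattice path from $a$ to $a'$, and let $\mathcal L$ be a line with direction $v$. If $W(a)=W(a')=0$, then*
$$|v\cdot(u(a')-u(a))|\le|v|\sum_{e\in\gamma}\big(|\eta(e)|+\operatorname{dist}(\hat e,\mathcal L)\,|\beta(e)|\big).$$

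*Proof.* Fix $x_0\in\mathcal L$ and put $\psi(x)=u(x)-W(x)(x-x_0)$. Then $\nabla\psi(e)=\eta(e)-\beta(e)(\hat e-x_0)$. Since $v\cdot\beta(e)v=0$, only the component of $\hat e-x_0$ orthogonal to $v$ contributes to $v\cdot\nabla\psi(e)$. Sum along $\gamma$. ∎

We also use Lipschitz percolation [DDGHS10, Theorem 1]. For site percolation on $\mathbb Z^2$ with parameter $\varrho$ close enough to $1$, there is almost surely a $1$-Lipschitz function $H:\mathbb Z\to\{1,2,\dots\}$ such that every site $(k,H(k))$ is open, and $H(0)$ has an exponential tail. Fix such a $\varrho$ and apply Proposition 5.1. All its constants now depend only on $d$, and $n\asymp\varepsilon^{-1/2}$.

*Proof of Proposition 6.1.* **Step 1: routes near lines.** Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis. Since $S$ is symmetric, some vector $v$ of the form $\mathbf e_i$ or $\mathbf e_i+\mathbf e_j$, with $j\neq i$, satisfies $|v\cdot Sv|\gtrsim|S|$. Let $w$ be a basis vector orthogonal to $v$.

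For $x\in\mathbb Z^d$, consider the $1$-Lipschitz functions $H:\mathbb Z\to\{1,2,\dots\}$ for which every site $x+kv+H(k)w$ is good. Let $h(x)$ be the least value of $H(0)$ among them, and put $y(x)=x+h(x)w$. Then $y(x)$ is good, the sites $y(x)$ and $y(x+v)$ are neighbours, and $h(x)$ has an exponential tail uniformly in $x$.

For large $L$, with probability at least $1/2$,
$$\max_{\|x\|\le L/n}h(x)\le\sqrt L,\qquad\sum_{\|x\|\le L/n}h(x)^4\lesssim(L/n)^d.\tag{6.1}$$
We work on this event.

Consider the $\asymp(L/n)^{d-1}$ base points $z$ with $z_i=0$ and $\|z\|\le L/(20n)$. For each of them, let $k_-<0<k_+$ be the integers closest to zero with $\|5n(z+kv)\|>L+4n$. Then $5n(k_+-k_-)\ge L$.

The sites $y(z+kv)$, for $k_-\le k\le k_+$, form a route of good sites. Its first and last boxes $Q$ are at distance more than $2n$ from $\Lambda_L$. By Proposition 5.1(b), the boxes $D$ along the route contain $\lceil\theta n^{d-6}\rceil$ edge-disjoint simple open paths joining these two end boxes.

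**Step 2: one line.** Let $(u,W)$ be a minimizer for $\mathcal E_L(S)$. Apply Lemma 6.2 to each of the paths, with $\mathcal L=5nz+\mathbb Rv$. The ends $a,a'$ of a path lie outside $\Lambda_L$, so
$$|v\cdot(u(a')-u(a))|=|v\cdot S(a'-a)|\ge L|v\cdot Sv|-O_p(\sqrt L)|S|.$$

By (6.1), only a bounded number of boxes $D$ on the route fail to be contained in $\Lambda_L$. Edges not meeting $\Lambda_L$ have $\beta=0$ and $|\eta|\le|S|$. They therefore contribute $O_p(1)|S|$ in total.

Every other edge of the paths is a two-arm edge. If it lies in $D_{y(x)}$, where $x=z+kv$, then its distance from $\mathcal L$ is $\lesssim n\,h(x)$.

Let $\mathcal E(y)$ be the energy of the open edges of $D_y$ that meet $\Lambda_L$. The paths are edge-disjoint, so Cauchy–Schwarz in each box and Proposition 5.1(a) give
$$n^{d-6}L|S|\lesssim n^{(d-4)/2}\Big(1+\frac{n^2}\kappa\Big)^{1/2}\sum_{k=k_-}^{k_+}h(z+kv)\,\mathcal E\big(y(z+kv)\big)^{1/2}+O_p(\sqrt L)|S|.\tag{6.2}$$

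**Step 3: all lines.** The points $x=z+kv$ are distinct as $z$ and $k$ vary, and they satisfy $\|x\|\le L/n$. Points with the same image $y(x)$ have distinct heights $h(x)$. Hence, for each site $y$,
$$\Big(\sum_{x:\,y(x)=y}h(x)\Big)^2\le\sum_{x:\,y(x)=y}h(x)^4.$$
Each edge lies in boundedly many boxes $D_y$, so $\sum_y\mathcal E(y)\lesssim\mathcal E_L(S)$.

Sum (6.2) over the base points, and apply Cauchy–Schwarz and (6.1). We obtain
$$n^{-5}L^d|S|\lesssim n^{-2}\Big(1+\frac{n^2}\kappa\Big)^{1/2}L^{d/2}\,\mathcal E_L(S)^{1/2}+O_p(L^{d-1/2})|S|.$$
For large $L$, it follows that with probability at least $1/2$,
$$L^{-d}\mathcal E_L(S)\gtrsim\frac{n^{-6}}{1+n^2/\kappa}\,|S|^2\asymp\varepsilon^3\min\{1,\kappa\varepsilon\}|S|^2 .$$
Take expectations and let $L\to\infty$. ∎

*Proof of Theorems 1.1 and 1.2.* Propositions 3.1 and 6.1 prove Theorem 1.2 for $p-p_c\le\varepsilon_0$, where $\varepsilon_0>0$ depends only on $d$. For larger $p$, the lower bound follows from monotonicity in $p$. The upper bound follows by testing with $u(x)=Sx$ and $W=0$. Theorem 1.1 is the case $\kappa=1$. ∎

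## References

[ACCFR83] M. Aizenman, J. T. Chayes, L. Chayes, J. Fröhlich and L. Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. *Comm. Math. Phys.* 92 (1983).

[AKS82] M. Ajtai, J. Komlós and E. Szemerédi. Largest random component of a $k$-cube. *Combinatorica* 2 (1982).

[AN84] M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[BA91] D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. *Ann. Probab.* 19 (1991).

[CH20] S. Chatterjee and J. Hanson. Restricted percolation critical exponents in high dimensions. *Comm. Pure Appl. Math.* 73 (2020).

[DDGHS10] N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow. Lipschitz percolation. *Electron. Commun. Probab.* 15 (2010).

[dG76] P.-G. de Gennes. On a relation between percolation theory and the elasticity of gels. *J. Physique Lett.* 37 (1976).

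[DT16] H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343 (2016).

[Fe85] S. Feng. Percolation properties of granular elastic networks in two dimensions. *Phys. Rev. B* 32 (1985).

[FH17] R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).

[FSHL84] S. Feng, P. N. Sen, B. I. Halperin and C. J. Lobb. Percolation on two-dimensional elastic networks with rotationally invariant bond-bending forces. *Phys. Rev. B* 30 (1984).

[GHL26] C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

[GJPSWY24] C. Gu, J. Jiang, Y. Peres, Z. Shi, H. Wu and F. Yang. Random walk on dynamical percolation in Euclidean lattices: separating critical and supercritical regimes. arXiv:2407.15162.

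[Gr99] G. Grimmett. *Percolation*, second edition. Springer, 1999.

[Ha90] T. Hara. Mean-field critical behaviour for correlation length for percolation in high dimensions. *Probab. Theory Related Fields* 86 (1990).

[Ha08] T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. *Ann. Probab.* 36 (2008).

[HMS23] T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. *Ann. Probab.* 51 (2023).

[KN11] G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. *J. Amer. Math. Soc.* 24 (2011).

[KW84] Y. Kantor and I. Webman. Elastic properties of random percolating systems. *Phys. Rev. Lett.* 52 (1984).

[LSS97] T. M. Liggett, R. H. Schonmann and A. M. Stacey. Domination by product measures. *Ann. Probab.* 25 (1997).

[MA26] C. Martínez-Arevalo. Slightly supercritical one-arm for Bernoulli percolation in high dimensions. arXiv:2612.24361.

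[RG85] S. Roux and E. Guyon. Mechanical percolation: a small beam lattice study. *J. Physique Lett.* 46 (1985).

[Ro86] S. Roux. Relation between elastic and scalar transport exponent in percolation. *J. Phys. A* 19 (1986).

[Sa86] M. Sahimi. Relation between the critical exponent of elastic percolation networks and the conductivity and geometrical exponents. *J. Phys. C* 19 (1986).

[ZBS86] J. G. Zabolitzky, D. J. Bergman and D. Stauffer. Precision calculation of elasticity for percolation. *J. Stat. Phys.* 44 (1986).
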